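# Profinitely dense free subgroups of optimal rank in arithmetic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aka, Gelander and Soifer proved that an arithmetic group $\Gamma$ with the congruence subgroup property has a profinitely dense free subgroup of rank at most $d(\widehat\Gamma)+2$. We show that the least possible rank is exactly $d(\widehat\Gamma)$, except when $d(\widehat\Gamma)=2$ and the ambient group has a factor of type $A_1$. In that case it is $2$ or $3$, and both values occur for groups with the same profinite completion. We also find the limiting probability that random elements generate a profinitely dense subgroup. The main tool is a geometric sieve for random walks on Zariski-dense subgroups of semisimple groups.

## 1. Introduction

Let $k$ be a number field and $\Sigma$ a finite set of places containing the archimedean ones. Let $\mathbf G\subset \mathrm{GL}_N$ be a connected, simply connected, semisimple $k$-group. By an *arithmetic group* we mean an infinite subgroup $\Gamma\le\mathbf G(\bar k)$ commensurable with $\mathbf G(\mathcal O_\Sigma)$. It has the *congruence subgroup property* (CSP) if the map
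$$\widehat{\mathbf G(\mathcal O_\Sigma)}\to\prod_{v\notin\Sigma}\mathbf G(\mathcal O_v)$$
has finite kernel.

Write $d(K)$ for the least number of topological generators of a profinite group $K$. Write $\alpha(\Gamma)$ for the least rank of a free subgroup of $\Gamma$ that is dense in the profinite completion $\widehat\Gamma$. Clearly $\alpha(\Gamma)\ge d(\widehat\Gamma)\ge2$.

### Previous results

Profinitely dense free subgroups go back to Margulis and Soifer [MS]. Finitely generated ones were constructed by Humphries [Hu] and by Soifer and Venkataramana [SV]. The best general bound I know is the main theorem of Aka, Gelander and Soifer [AGS]: if $k=\mathbb Q$, $\Sigma=\{\infty\}$ and $\Gamma$ has the CSP, then
$$\alpha(\Gamma)\le d(\widehat\Gamma)+2 .$$

They asked whether $\alpha(\mathrm{SL}_n(\mathbb Z))=2$ for $n\ge3$. Detinko, Flannery and Hulpke [DFH, §3.3] gave a computer-verified pair for $n=3$ and state that examples for $n>3$ can be constructed similarly. Rivin [Ri] announced, with a sketch, work with Capdeboscq showing that random subgroups of $\mathrm{SL}_n(\mathbb Z)$ are profinitely dense with positive probability.

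### New results

Call an integer $m$ *admissible* for a semisimple group if $m\ge2$, and if moreover $m\ge3$ when the group has a simple factor of type $A_1$ over the algebraic closure.

**Theorem A.** *Let $\Gamma$ be an arithmetic group with the CSP. Then*
$$\alpha(\Gamma)=d(\widehat\Gamma),$$
*unless $d(\widehat\Gamma)=2$ and $\mathbf G$ has a factor of type $A_1$, in which case $\alpha(\Gamma)\in\{2,3\}$.*

*More precisely, let $m\ge d(\widehat\Gamma)$ be admissible. Then every generating $m$-tuple of every finite quotient of $\Gamma$ lifts to a free basis of a profinitely dense subgroup of $\Gamma$.*

This includes $\alpha(\mathrm{SL}_n(\mathbb Z))=2$ for all $n\ge3$. For another example, let $\Gamma$ be the principal congruence subgroup of odd prime level $p$ in $\mathrm{SL}_n(\mathbb Z)$, $n\ge3$. Its profinite completion is the product of a uniform pro-$p$ group of dimension $n^2-1$ and a two-generated group with no nontrivial abelian quotient. Hence $\alpha(\Gamma)=n^2-1$, so the lower bound noted in [AGS] is exact.

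The exception in Theorem A cannot be removed. In fact, no formula in terms of $\widehat\Gamma$ covers it.

**Theorem B.** *The group $\mathrm{SL}_2(\mathbb Z[\sqrt{79}])$, which has the CSP, has finite-index subgroups $\Gamma_1,\Gamma_2$ with $\widehat\Gamma_1\cong\widehat\Gamma_2$, $\alpha(\Gamma_1)=2$ and $\alpha(\Gamma_2)=3$.*

Theorem A comes from an asymptotic formula that also applies to thin groups. A *random walk* $X_n$ on a group will always mean a product of $n$ independent elements with law $\mu$, where $\mu$ is symmetric, $\mu(1)>0$, and the support of $\mu$ is a finite generating set. Let $P(K,m)$ be the probability that $m$ Haar-random elements topologically generate $K$.

**Theorem C.** *Let $(\Gamma,K)$ be one of the following.*

*(a) $\Gamma$ is an arithmetic group with the CSP, and $K=\widehat\Gamma$.*

*(b) $\Gamma$ is a finitely generated Zariski-dense subgroup of $G(\mathbb Z[1/q])$, where $G\neq1$ is a connected, simply connected, semisimple $\mathbb Q$-group, and $K$ is its closure in $\prod_{p\nmid q}G(\mathbb Z_p)$.*

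*Let $m$ be admissible, and let $\mathbf X_n$ be an $m$-tuple of independent copies of a random walk on $\Gamma$. Then, for some $c>0$,*
$$\mathbb P\big(\langle\mathbf X_n\rangle\text{ is dense in }K\big)=P(K,m)+O(e^{-cn}).$$
*The probability that $\mathbf X_n$ is a free basis of a dense subgroup also tends to $P(K,m)$. This limit is positive whenever $m\ge d(K)$.*

Expansion controls the reductions of $\mathbf X_n$ modulo primes up to $e^{\delta n}$, for a small $\delta>0$. Density, however, requires control of all primes. The following analogue of Ekedahl's sieve [Ek] provides it. Throughout, subvarieties of matrix space over $\mathbb Q$ are extended to $\mathbb Z[1/q]$ by taking Zariski closures.

**Theorem D.** *Let $H\subset\mathrm{GL}_N$ be a connected semisimple $\mathbb Q$-group, and let $X_n$ be a random walk on a finitely generated Zariski-dense subgroup $\Delta\le H(\mathbb Z[1/q])$. Let $Z\subset H$ be a closed $\mathbb Q$-subvariety, possibly reducible, of codimension at least $2$. There is $c>0$ such that, for all $n,M\ge1$,*
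$$\mathbb P\big(X_n \bmod p\in Z(\mathbb F_p)\text{ for some prime }p>M,\ p\nmid q\big)\ll M^{-1}+e^{-cn}.$$

The idea is that $J$ translates of $Z$ lie on one hypersurface $F=0$ of degree $O(\sqrt J)$. The value of $F$ at a point of the walk has only $O(\sqrt J)$ large prime factors. So the point avoids most of the $J$ translates modulo every large prime.

Sieving by expansion follows [BGS] and [LM]. Cao and Huang [CH] combined a bound on the number of prime factors with a pigeonhole argument over translates. The auxiliary polynomial used here replaces their use of an invariant function. As a by-product, §8 extends their theorem on arithmetic purity of strong approximation.

## 2. Results used

For a subgroup $L\le \mathrm{GL}_N(\mathbb F_p)$, let $L^+$ be the subgroup generated by its elements of order $p$.

**(R1) Strong approximation** ([MVW], [We], [No, §5]). Let $\Delta\le H(\mathbb Z[1/q])$ be as in Theorem D. For all large $p$, the image of $\Delta$ modulo $p$ contains $H(\mathbb F_p)^+$, and $|H(\mathbb F_p)^+|\gg p^{\dim H}$. If $H$ is simply connected, the closure of $\Delta$ in $\prod_{p\nmid q}H(\mathbb Z_p)$ is open.

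**(R2) Expansion** (Salehi Golsefidy and Varjú [SGV, Theorem 1]). For such $\Delta$, the Cayley graphs of $\Delta\bmod s$, with $s$ squarefree and prime to $q$, form a family of expanders. Thus there is $\lambda\in(0,1)$ such that the law of $X_n\bmod s$ differs from the uniform law by at most $\lambda^n$ at each point.

**(R3) Nori's theorem** ([No, Theorem B]). Let $p$ be large in terms of $N$, and let $L\le\mathrm{GL}_N(\mathbb F_p)$. Let $\tilde L$ be the connected algebraic group generated by the one-parameter groups $t\mapsto\exp(t\log x)$, for $x\in L$ of order $p$. Then $L^+=\tilde L(\mathbb F_p)^+$.

**(R4) Freeness** (Aoun [Ao, Corollary 1.2]). In a finitely generated linear group that is not virtually solvable, $m$ independent copies of a random walk freely generate a free group with probability tending to $1$.

We also use the elementary bound $(\deg Y)\,p^{\dim Y}$ for the number of $\mathbb F_p$-points of an affine variety $Y$. Here $\deg Y$ is the sum of the degrees of the components.

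## 3. Proof of Theorem D

Put $d=\dim H$ and $R=\mathbb Z[1/q]$. Implied constants depend only on the data of the theorem, not on $n$, $M$ or $p$. Replacing $q$ by a multiple affects the statement only for bounded $M$, where it is trivial. We may also assume that $Z$ is nonempty and $n$ is large.

Choose an integer polynomial $f$ in the matrix entries that vanishes on $Z$ but not on $H$, and choose $y_0\in\Delta$ with $f(y_0)\ne0$. Enlarge $q$ so that $f(y_0)\in R^\times$ and $qg$ is an integer matrix for all $g\in\operatorname{supp}\mu$.

Let $\Delta(n)$ be the support of the law of $X_n$. For $x\in\Delta(n)$, the matrices $q^nx^{\pm1}$ have integer entries of size at most $e^{O(n)}$. Write $\|P\|$ for the sum of the absolute values of the coefficients of a polynomial $P$. If $P$ has integer coefficients and degree at most $D$, then
$$q^{Dn}P(x)\in\mathbb Z,\qquad |q^{Dn}P(x)|\le\|P\|\,e^{O(Dn)}\qquad(x\in\Delta(n)).\tag{1}$$

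### Small primes

By (R1) and (R2), there is $\delta>0$ such that
$$\mathbb P(X_n\equiv g \bmod p)\ll p^{-d}\qquad\text{for } p\le e^{\delta n},\ p\nmid q,\ g\in H(\mathbb F_p).\tag{2}$$
Since $|Z(\mathbb F_p)|\ll p^{d-2}$, the primes $M<p\le e^{\delta n}$ contribute $O(\sum_{p>M}p^{-2})=O(1/M)$.

Call a prime $p\nmid q$ *big* if $p>e^{\delta n}$. Call $x\in\Delta$ *exceptional* if $x\bmod p\in Z(\mathbb F_p)$ for some big $p$. It remains to prove that
$$\mathbb P(X_n\text{ is exceptional})\ll e^{-cn}.\tag{3}$$

### Two lemmas

Fix matrix entries $t_1,\dots,t_d$ that are algebraically independent as functions on $H$. An integer polynomial is *primitive* if its coefficients have greatest common divisor $1$.

**Lemma 1.** *Let $J,n_0\ge1$ and $h_1,\dots,h_J\in\Delta(n_0)$. There is a primitive $F\in\mathbb Z[t_1,\dots,t_d]$ with*
$$\deg F\ll\sqrt J,\qquad \log\|F\|\ll n_0\sqrt J,$$
*and with the following property. If $x\in\Delta$, $p\nmid q$, and $xh_j\bmod p\in Z(\mathbb F_p)$ for some $j$, then $F(x)\in pR$.*

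*Proof.* Let $Z'$ be a $\mathbb Q$-irreducible component of $Z$, of dimension $d'\le d-2$. Its function field is a finite extension of a rational function field $\mathbb Q(s_1,\dots,s_{d'})$. Fix a basis of this extension. Multiplication by the matrix coordinates $z_{uv}$ is then given by commuting matrices $A_{uv}/b$, where $A_{uv}$ has entries in $\mathbb Z[s]$ and $0\neq b\in\mathbb Z[s]$.

Let $D\ge1$. An integer polynomial $P(z)$ of degree at most $D$ vanishes on $Z'$ if and only if the matrix $b^DP\big((A_{uv}/b)_{u,v}\big)$ is zero. The entries of this matrix are polynomials in $s$ of degree $O(D)$. Their coefficients depend linearly on $P$ and are integers of size at most $\|P\|e^{O(D)}$. So vanishing on all of $Z$ amounts to the vanishing of $O(D^{d-2})$ such coefficients.

Now let $F$ be an unknown polynomial of degree at most $D$ in $t_1,\dots,t_d$. Require that each polynomial
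$$P_j(z)=q^{Dn_0}F(zh_j^{-1})$$
vanish on $Z$. When $F$ is a monomial, $P_j$ is an integer polynomial with $\|P_j\|\le e^{O(Dn_0)}$. We therefore get at most $C_1JD^{d-2}$ homogeneous linear equations for the coefficients of $F$, where $C_1$ is a constant. These equations have integer coefficients of size at most $e^{O(Dn_0)}$.

There are $\binom{D+d}{d}\ge D^d/d!$ unknowns. For $D=\lceil(2\,d!\,C_1J)^{1/2}\rceil$, this is at least twice the number of equations. Siegel's lemma gives a nonzero integer solution with $\|F\|\le e^{O(Dn_0)}$. Dividing by the greatest common divisor of the coefficients makes $F$ primitive.

The polynomial $z\mapsto F(zh_j^{-1})$ has coefficients in $R$ and vanishes on $Z$. It therefore vanishes on the closure of $Z$ over $R$, and hence on $Z(\mathbb F_p)$ for every $p\nmid q$. Take $z=xh_j$. ∎

**Lemma 2.** *There are $r\ge1$ and an integer polynomial $W$ in the entries of $r$ matrices, not identically zero on $H^r$, with the following property. If $x,h_1,\dots,h_r\in\Delta$, $p\nmid q$, and $xh_j\bmod p\in Z(\mathbb F_p)$ for all $j$, then $W(h_1,\dots,h_r)\in pR$.*

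*Proof.* Restrict to $H$ all polynomials over $R$ of degree at most $\deg f$. These restrictions form a finitely generated torsion-free $R$-module, which is therefore free. Choose a basis $v_1,\dots,v_r$ represented by integer polynomials, and put
$$W(h_1,\dots,h_r)=\det\big(v_i(h_j)\big).$$
The $v_i$ are linearly independent functions on $H$, so $W\not\equiv0$ on $H^r$.

For $x\in\Delta$ we can write $f(xy)=\sum_i a_iv_i(y)$ as functions of $y\in H$, with $a_i\in R$. At $y=x^{-1}y_0$ the value is a unit, so the vector $(a_i)$ is nonzero modulo $p$. By hypothesis, $\sum_ia_iv_i(h_j)\equiv0\pmod p$ for every $j$. Hence the determinant vanishes modulo $p$. ∎

### Big primes

Put $n_0=\lfloor\varepsilon n\rfloor$, where $0<\varepsilon\le1/2$ is fixed. By the estimate (1), applied to $r$ matrices, we can take $\varepsilon$ so small that no nonzero value of $W$ on $\Delta(n_0)^r$ is divisible by a big prime. Put
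$$J=\lceil e^{\delta n_0/(r+1)}\rceil .$$

Choose $x,h_1,\dots,h_J$ independently, with $x$ distributed as $X_{n-n_0}$ and each $h_j$ as $X_{n_0}$. Then each $xh_j$ is distributed as $X_n$. Let $F$ be given by Lemma 1. It depends only on the $h_j$, so it is independent of $x$. Let $\mathcal E$ be the event that $F(x)\ne0$ and that $W(h_{j_1},\dots,h_{j_r})\ne0$ whenever $j_1<\dots<j_r$.

We first show that $\mathcal E$ fails with probability $O(1/J)$. Take a prime $\ell$ with $\frac12e^{\delta n_0}<\ell\le e^{\delta n_0}$. Since $n$ is large, $\ell\nmid q$ and:

- $H\bmod\ell$ is geometrically integral, of dimension $d$ and bounded degree;
- the $t_i$ remain algebraically independent on $H\bmod \ell$;
- $W$ remains nonzero on $H^r\bmod\ell$.

Since $F$ is primitive, it is also nonzero on $H\bmod\ell$. By Bézout's inequality, $F$ has $O(\sqrt J\,\ell^{d-1})$ zeros in $H(\mathbb F_\ell)$, and $W$ has $O(\ell^{rd-1})$ zeros in $H(\mathbb F_\ell)^r$. Estimate (2) applies modulo $\ell$ to $x$ and to each $h_j$. Therefore
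$$\mathbb P(\mathcal E\text{ fails})\ll\frac{\sqrt J+J^r}{\ell}\ll\frac1J .$$

Suppose now that $\mathcal E$ holds. By (1), the numerator of $F(x)$ is a nonzero integer of size at most $e^{O(n\sqrt J)}$. It therefore has $O(\sqrt J)$ big prime factors. By Lemma 1, every big prime that makes some $xh_j$ exceptional is one of these factors. By Lemma 2 and the choice of $\varepsilon$, each such prime does so for at most $r-1$ indices $j$. Thus only $O(\sqrt J)$ indices $j$ have $xh_j$ exceptional.

Taking expectations gives
$$\mathbb P(X_n\text{ is exceptional})=\frac1J\,\mathbb E\,\#\{j:xh_j\text{ is exceptional}\}\ll\frac1{\sqrt J}+\frac1J .$$
Since $J$ grows exponentially with $n$, this proves (3) and Theorem D. ∎

## 4. Non-generating tuples have codimension two

In §§4–6, $G\ne1$ is a connected, simply connected, semisimple $\mathbb Q$-group with Lie algebra $\mathfrak g$ of dimension $d$. We put
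$$H=\operatorname{Ad}G=\operatorname{Aut}(\mathfrak g)^\circ\subset\mathrm{GL}_d .$$

**Proposition 3.** *Let $m$ be admissible for $G$. There is a closed $\mathbb Q$-subvariety $Z\subset H^m$ of codimension at least $2$ such that, for all large $p$, every tuple in $H(\mathbb F_p)^m\setminus Z(\mathbb F_p)$ generates a group containing $H(\mathbb F_p)^+$.*

*Proof.* **Definition of $Z$.** Over a finite Galois extension $E/\mathbb Q$, write $\mathfrak g=\bigoplus_{i\ge1}\mathfrak g_i$ with each $\mathfrak g_i$ an absolutely simple ideal.

By Jordan's theorem there is $j_0=j_0(d)$ such that every finite subgroup of $\mathrm{GL}_d(\overline{\mathbb F}_p)$ of order prime to $p$ has an abelian subgroup of index at most $j_0$. In the free group of rank $m$, the intersection of all subgroups of index at most $j_0$ has finite index. Fix a finite set $\mathcal W$ of words generating this intersection.

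Define closed subsets of $H^m$ by the following conditions on a tuple $g$.

- $Y_0$: the words of length at most $d^2$ in $g$ span a subspace of $\operatorname{End}(\mathfrak g)$ of dimension less than $\sum_i(\dim\mathfrak g_i)^2$.
- $Y_i$, for $i\geq1$: the operators $w(g)|_{\mathfrak g_i}$, $w\in\mathcal W$, commute pairwise.

Their union $Z$ is Galois stable, so it is defined over $\mathbb Q$.

**Codimension.** Work over $\mathbb C$. The $\mathfrak g_i$ are pairwise non-isomorphic irreducible $H$-modules. Hence a Zariski-dense subgroup spans $\bigoplus\operatorname{End}(\mathfrak g_i)$, and words of length at most $d^2$ in its generators suffice to span. Its finite-index subgroups are also Zariski dense, so they act non-commutatively on each $\mathfrak g_i$. Thus no tuple in $Z$ generates a Zariski-dense subgroup.

By the Borel–Tits theorem, every tuple in $Z$ therefore lies in a proper algebraic subgroup $P$ that is either parabolic or reductive (possibly disconnected). There are countably many conjugacy classes of such $P$. Indeed, reductive subgroups are complexifications of compact subgroups, and a compact Lie group has countably many conjugacy classes of closed subgroups [Pa].

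The tuples lying in some conjugate of $P$ form a constructible set of dimension at most $m\dim P+\dim(H/P)$. Its codimension in $H^m$ is thus at least
$$(m-1)\dim(H/P).\tag{4}$$

If $P$ is reductive, then $\operatorname{Lie}P$ has a $P$-invariant complement in $\mathfrak g$. A one-dimensional complement would be an ideal of $\mathfrak g$, so $\dim(H/P)\ge2$. If $P$ is parabolic of codimension one, its unipotent radical is a single root group, which forces a factor of type $A_1$. So (4) is at least $2$ for admissible $m$.

An irreducible complex variety is not a countable union of proper closed subvarieties. Hence each component of $Z$ lies in the closure of one of these constructible sets, and has codimension at least $2$.

**Reduction modulo $p$.** Let $p$ be large, and reduce everything modulo a prime of $E$ above $p$. Over $\overline{\mathbb F}_p$ we still have the $H$-invariant decomposition $\mathfrak g=\bigoplus\mathfrak g_i$, as well as $H=\operatorname{Aut}(\mathfrak g)^\circ$ and $\operatorname{Lie}H=\operatorname{ad}\mathfrak g\cong\mathfrak g$. By the Nullstellensatz, for large $p$ every solution of the reduced equations of one of the $Y_i$ lies in $Z$.

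Let $g\in H(\mathbb F_p)^m\setminus Z(\mathbb F_p)$ and $L=\langle g\rangle$. Since $g\notin Y_0$, the group $L$ spans $\bigoplus\operatorname{End}(\mathfrak g_i)$. So every $L$-invariant subspace of $\mathfrak g$ is a sum of some of the $\mathfrak g_i$.

Since $g\notin Y_i$, the image of $L$ in $\mathrm{GL}(\mathfrak g_i)$ has no abelian subgroup of index at most $j_0$. Its order is therefore divisible by $p$. So $L$ has a $p$-element $x_i$ acting nontrivially on $\mathfrak g_i$. As $p>d$, this element has order $p$.

For $x\in L$ of order $p$, the matrix $\exp(t\log x)$ is a polynomial in $t$ of degree less than $d$. It preserves the Lie bracket for all $t\in\mathbb F_p$, and hence for all $t$ once $p>2d$. Thus Nori's group $\tilde L$ lies in $H$.

The Lie algebra of $\tilde L$ is $L$-invariant and contains each $\log x_i$, which acts nontrivially on $\mathfrak g_i$. So it is all of $\operatorname{ad}\mathfrak g$, and $\tilde L=H$. By (R3), $L\supseteq H(\mathbb F_p)^+$. ∎

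## 5. A criterion for generating $K$

Let $\Gamma$ be a finitely generated dense subgroup of a profinite group $K$. Say that $(\Gamma,K)$ is *of type $G$* if there are a homomorphism $\rho:\Gamma\to H(\mathbb Q)$ with Zariski-dense image, a finite set $S$ of primes, and an open subgroup
$$U=\prod_{p\in S}U_p\times\prod_{p\notin S}G(\mathbb Z_p)\le K,$$
such that:

- each $U_p$ is a topologically finitely generated, virtually pro-$p$ group;
- $\rho(\gamma)=\operatorname{Ad}(\gamma_p)$ for all $\gamma\in\Gamma\cap U$ and $p\notin S$, where $\gamma_p$ is the $p$-th coordinate of $\gamma$.

The set $S$ can be enlarged freely, by putting $U_p=G(\mathbb Z_p)$ for the new primes.

**Lemma 4.** *Each pair in Theorem C is of type $G$ for a group $G$ for which $m$ is admissible.*

*Proof.* Case (b) follows from (R1), with $\rho=\operatorname{Ad}$.

In case (a), $\Gamma$ is finitely generated [PR, Chapter 5] and linear, so it embeds in $\widehat\Gamma$. Write $\mathbf G=\mathbf G'\times\mathbf G''$, where $\mathbf G''$ is the product of the $k$-simple factors that are compact at every place of $\Sigma$. Then $\mathbf G''(\mathcal O_\Sigma)$ is finite, so $\Gamma$ is commensurable with $\Lambda=\mathbf G'(\mathcal O_\Sigma)$, and $\mathbf G'\ne1$. Put $G=\operatorname{Res}_{k/\mathbb Q}\mathbf G'$.

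The map $\widehat\Lambda\to\prod_{v\notin\Sigma}\mathbf G'(\mathcal O_v)$ is onto by strong approximation [PR, Theorem 7.12], and has finite kernel by the CSP. The group $\widehat{\Gamma\cap\Lambda}$ is open in both $\widehat\Gamma$ and $\widehat\Lambda$. So it has an open subgroup $U$ that maps isomorphically onto an open subgroup of $\prod_v\mathbf G'(\mathcal O_v)$ of product form. Grouping the places above each $p$ puts $U$ in the required shape.

The group $\Gamma_U=\Gamma\cap U$ lies in $G(\mathbb Q)$ and is dense in $U$. Hence it and its finite-index subgroups are Zariski dense in $G$. Conjugation by $\gamma\in\Gamma$ is an inner automorphism of $\mathbf G'$ over $\bar k$. It sends the Zariski-dense set of $k$-points $\Gamma_U\cap\gamma^{-1}\Gamma_U\gamma$ to $k$-points, so it is defined over $k$. This gives the required homomorphism $\rho:\Gamma\to\mathbf G'_{\rm ad}(k)=H(\mathbb Q)$. ∎

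Fix a pair of type $G$. Enlarge $S$ so that it contains all primes up to $\max(7,[K:U])$, and so that $\rho(\Gamma)\subset H(\mathbb Z_p)$ for $p\notin S$. We may also assume the following standard facts for $p\notin S$ (see [MVW] and [LS, Window 9]).

**(F1)** The group $G(\mathbb F_p)$ is a product of quasisimple groups of Lie type in characteristic $p$. The map $\operatorname{Ad}$ identifies its quotient by its centre with $H(\mathbb F_p)^+$.

**(F2)** The map $G(\mathbb Z_p)\to H(\mathbb F_p)^+$ is onto, and no proper closed subgroup maps onto $H(\mathbb F_p)^+$.

We recall the reason for the last assertion. Such a subgroup maps onto the perfect group $G(\mathbb F_p)$. For large $p$, any lift $y$ of a unipotent $x\in G(\mathbb F_p)$ satisfies $y^p\equiv1+p\log x\pmod{p^2}$, and the elements $\log x$ span the Lie algebra over $\mathbb F_p$. So the subgroup surjects modulo $p^2$. Taking $p$-th powers shows that it surjects modulo every power of $p$.

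By (F1) and (F2), the simple quotients of $G(\mathbb Z_p)$ are of Lie type in characteristic $p$. Such simple groups in distinct characteristics greater than $7$ are not isomorphic.

For $p\notin S$, the reduction of $\rho$ modulo $p$ agrees on $\Gamma\cap U$ with the continuous map $U\to G(\mathbb Z_p)\to H(\mathbb F_p)^+$. It therefore extends to a continuous homomorphism
$$\rho_p:K\to H(\mathbb F_p),$$
whose restriction to $U$ is that map.

**Lemma 5.** *If $S$ is large enough, there is an open normal subgroup $K_1$ of $K$, contained in $U$, with the following property. A closed subgroup $L\le K$ equals $K$ if and only if*
$$LK_1=K\qquad\text{and}\qquad\rho_p(L)\supseteq H(\mathbb F_p)^+\ \text{ for all }p\notin S .$$

*Proof.* The group $U_S=\prod_{p\in S}U_p$ has open Frattini subgroup $\Phi(U_S)$, because each factor does. In particular it has finitely many simple quotients. Enlarging $S$ only adds factors $G(\mathbb Z_p)$ to $U_S$. So for large $S$, no two of the groups $U_S$ and $G(\mathbb Z_p)$, $p\notin S$, have a common simple quotient. Choose an open normal subgroup $K_1$ of $K$ inside $\Phi(U_S)\times\prod_{p\notin S}G(\mathbb Z_p)$.

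The conditions are clearly necessary. Suppose they hold, and put $L_1=L\cap U$. Then $L_1K_1=U$, so $L_1$ projects onto $U_S$.

For $p\notin S$, the index of $\rho_p(L_1)$ in $\rho_p(L)$ is at most $[K:U]<p$. So $\rho_p(L_1)$ contains every element of order $p$ of $\rho_p(L)$, and hence contains $H(\mathbb F_p)^+$. By (F2), $L_1$ projects onto $G(\mathbb Z_p)$.

By Goursat's lemma and induction, $L_1$ projects onto every finite product of these factors. Since $L_1$ is closed, $L_1=U$. Then $K_1\le L$, so $L=K$. ∎

## 6. Proofs of Theorems A and C

Let $\nu$ be the Haar probability measure on $K^m$, and let $\mathrm{Gen}\subset K^m$ be the set of topologically generating tuples.

**Proposition 6.** *Let $(\Gamma,K)$ be of type $G$, let $m$ be admissible for $G$, and let $\Omega\subset K^m$ be open and closed. Then:*

*(i) $\mathbb P(\mathbf X_n\in\Omega\cap\mathrm{Gen})=\nu(\Omega\cap\mathrm{Gen})+O(e^{-cn})$ for some $c>0$;*

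*(ii) if $\Omega\cap\mathrm{Gen}$ is nonempty, then it has positive measure.*

*Proof.* Take $S$ so large that Lemma 5 holds and Proposition 3 holds for all $p\notin S$. Lemma 5 remains true if $K_1$ is made smaller, so assume that $\Omega$ is a union of cosets of $K_1^m$. In this proof, $p$ denotes a prime outside $S$, and $s$ a squarefree product of such primes.

Let $A$ be the set of $g\in\Omega$ that generate $K/K_1$. Put
$$B_p=\{g\in K^m:\langle\rho_p(g)\rangle\not\supseteq H(\mathbb F_p)^+\},\qquad B_s=\bigcap_{p\mid s}B_p,\qquad B_1=K^m .$$
By Lemma 5,
$$\Omega\cap\mathrm{Gen}=A\setminus\bigcup_pB_p.\tag{5}$$

**Haar measure of $B_s$.** On each coset of $U^m$, the variables $\rho_p(g)$ are independent, and each is uniform on a coset of $(H(\mathbb F_p)^+)^m$. Such a coset has $\gg p^{md}$ elements. By Proposition 3, $\rho_p(B_p)$ lies in $Z(\mathbb F_p)$, which has $O(p^{md-2})$ elements. So $\rho_p(B_p)$ occupies a proportion at most $C_0p^{-2}$ of each such coset, for a constant $C_0$. Writing $\omega(s)$ for the number of prime factors of $s$, we get
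$$\nu(B_s)\le C_0^{\omega(s)}s^{-2}\ll s^{-3/2}.\tag{6}$$

**Equidistribution.** Put $K_s=K_1\cap\bigcap_{p\mid s}\ker\rho_p$. The group $K_1/K_s$ is the reduction modulo $s$ of $\rho(\Gamma\cap K_1)$, which is finitely generated and Zariski dense in $H$. By (R2), these quotients of $\Gamma\cap K_1$ form a family of expanders.

So do the quotients $K/K_s$ of $\Gamma$. Indeed, an almost $\Gamma$-invariant unit vector in $\ell^2(K/K_s)$ is close to a $K_1$-invariant vector, uniformly in $s$. That vector is an almost invariant function on the fixed finite group $K/K_1$, so it is close to a constant.

Since $|K/K_s|\ll s^{d^2}$, there is $\lambda\in(0,1)$ such that
$$|\mathbb P(\mathbf X_n\in Y)-\nu(Y)|\ll s^{d^2}\lambda^n\tag{7}$$
for every union $Y$ of cosets of $K_s^m$. In particular, (7) applies to $B_s$ and to $A\cap B_s$.

**Proof of (i).** Let $M\ge2$, and let $b(g)$ be the product of the primes $p\le M$ with $g\in B_p$. We claim that
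$$\Big|\mathbf 1_{b(g)=1}-\sum_{s\le M}(-1)^{\omega(s)}\mathbf 1_{B_s}(g)\Big|\le\sum_{M<s\le M^2}\mathbf 1_{B_s}(g).\tag{8}$$
The nonzero terms of the sum on the left correspond to the divisors $s\le M$ of $b(g)$. If $b(g)=1$, the left side is zero. Otherwise, fix a prime $p_0\mid b(g)$ and pair each divisor $s$ of $b(g)/p_0$ with $sp_0$. A pair contributes nothing unless $s\le M<sp_0$. In that case it contributes $\pm1$, and $sp_0$ is counted on the right. This proves (8).

Integrate (8) over $A$, against both $\nu$ and the law of $\mathbf X_n$. By (6) and (7), the two measures of $A\setminus\bigcup_{p\le M}B_p$ differ by
$$O\big(M^{2d^2+2}\lambda^n+M^{-1/2}\big).$$

The set $\bigcup_{p>M}B_p$ has Haar measure $O(1/M)$. Apply Theorem D to the random walk $\rho(\mathbf X_n)$ on $\rho(\Gamma)^m\le H^m(\mathbb Q)$ and to the variety $Z$ of Proposition 3. It gives, for some $c'>0$,
$$\mathbb P\Big(\mathbf X_n\in\bigcup_{p>M}B_p\Big)\ll M^{-1}+e^{-c'n}.$$
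Now take $M=e^{\varepsilon n}$ with $\varepsilon>0$ small, and use (5).

**Proof of (ii).** Let $g\in\Omega\cap\mathrm{Gen}$. Choose $M>\max S$ so large that $K_1\supseteq\prod_{p>M}G(\mathbb Z_p)$ and $C_0\sum_{p>M}p^{-2}<1/2$. Let $s$ be the product of the primes $p\le M$ outside $S$.

The open set $gK_s^m$ lies in $A$ and misses $B_p$ for all $p\le M$. For $p>M$ we have $\rho_p(K_s)=H(\mathbb F_p)^+$, so $B_p$ has relative measure at most $C_0p^{-2}$ in $gK_s^m$. By (5), at least half of $gK_s^m$ lies in $\Omega\cap\mathrm{Gen}$. ∎

**Proof of Theorem C.** Apply Lemma 4 and Proposition 6 with $\Omega=K^m$. The statement about free bases follows from (R4). ∎

**Proof of Theorem A.** Let $m\ge d(\widehat\Gamma)$ be admissible. Fix a generating $m$-tuple of a finite quotient of $\Gamma$, and let $\Omega\subset\widehat\Gamma^m$ be the set of its lifts. By Gaschütz's lemma [RZ, Proposition 2.5.4], some lift topologically generates $\widehat\Gamma$.

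By Proposition 6, $\mathbb P(\mathbf X_n\in\Omega\cap\mathrm{Gen})$ has a positive limit. By (R4), $\mathbf X_n$ is a free basis of the group it generates with probability tending to $1$. So for large $n$, some tuple in $\Gamma^m$ has both properties.

For the statement about $\alpha(\Gamma)$, take $m=d(\widehat\Gamma)$ if this is admissible, and $m=3$ otherwise. ∎

## 7. Proof of Theorem B

The obstruction is an ideal class. To keep the profinite completion fixed we interchange two isomorphic local factors, a familiar device (compare [Ak]).

Let $\mathcal O=\mathbb Z[\sqrt{79}]$, the ring of integers of a real quadratic field of class number $3$. By Serre [Se], the profinite completion of $\mathrm{SL}_2(\mathcal O)$ is $\mathrm{SL}_2(\widehat{\mathcal O})$.

For a subgroup $L\le\mathrm{SL}_2(\widehat{\mathcal O})$, let $I(L)$ be the closed ideal of $\widehat{\mathcal O}$ generated by all $\det(uv-vu)$ with $u,v\in L$. It depends only on the closure of $L$.

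**Lemma 7.** *For $x,y\in\mathrm{SL}_2(\mathcal O)$ we have $I(\langle x,y\rangle)=\det(xy-yx)\,\widehat{\mathcal O}$.*

*Proof.* Put $z=xy-yx$, and let $\mathcal A$ be the unital $\mathcal O$-algebra generated by $x$ and $y$. By Cayley–Hamilton, $\mathcal A$ contains $x^{-1}$ and $y^{-1}$, and
$$xz+zx=x^2y-yx^2=\operatorname{tr}(x)\,z .$$
Similarly, $yz+zy=\operatorname{tr}(y)\,z$. So $\mathcal Az$ is a two-sided ideal, and $\mathcal A/\mathcal Az$ is commutative. For $u,v\in\mathcal A$ we thus have $uv-vu\in\mathcal Az$, so $\det z$ divides $\det(uv-vu)$. ∎

Let $\mathfrak p$ be a non-principal prime ideal of $\mathcal O$. Its class has order $3$, so it is neither inert nor ramified. Thus $p\mathcal O=\mathfrak p\mathfrak p'$ with $\mathfrak p'\ne\mathfrak p$, and both completions are $\mathbb Z_p$. Let $\theta$ be the automorphism of $\widehat{\mathcal O}=\prod_v\mathcal O_v$ that interchanges these two factors and fixes the others.

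Choose $t\in\mathfrak p\setminus(\mathfrak p^2\cup\mathfrak p')$. Adding a multiple of $p^2$, assume that $t\ge4$ as a real number. Then $t\mathcal O=\mathfrak p\mathfrak a$ with $\mathfrak a$ prime to $p$, and $t$ differs from its Galois conjugate $t'$. Put
$$a=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\t&1\end{pmatrix}.$$
A real diagonal conjugation makes both nonzero off-diagonal entries equal to $\sqrt t\ge2$. By the classical ping-pong argument, $\langle a,b\rangle$ is free of rank $2$.

This group is Zariski dense in the restriction of scalars of $\mathrm{SL}_2$ to $\mathbb Q$. To see this, let $e_+$ and $e_-$ be the standard nilpotent elements of $\mathfrak{sl}_2$. The complex Lie algebra of the Zariski closure contains $(e_+,e_+)$ and $(te_-,t'e_-)$. Taking brackets gives $(te_+,t'e_+)$. Since $t\neq t'$, we get $(e_+,0)$ and $(0,e_+)$. Further brackets with $(te_-,t'e_-)$ give all of $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$.

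By (R1), the closure $C$ of $\langle a,b\rangle$ in $\mathrm{SL}_2(\widehat{\mathcal O})$ is open. Put
$$\Gamma_1=\mathrm{SL}_2(\mathcal O)\cap C,\qquad\Gamma_2=\mathrm{SL}_2(\mathcal O)\cap\theta(C).$$
Then $\widehat\Gamma_1=C\cong\theta(C)=\widehat\Gamma_2$. By construction, $d(C)=\alpha(\Gamma_1)=2$.

Since $\det(ab-ba)=-t^2$, Lemma 7 gives $I(C)=(\mathfrak p\mathfrak a)^2\widehat{\mathcal O}$. Therefore
$$I(\theta(C))=\theta(I(C))=(\mathfrak p'\mathfrak a)^2\widehat{\mathcal O}.$$
If two elements of $\Gamma_2$ generated a dense subgroup of $\theta(C)$, then $(\mathfrak p'\mathfrak a)^2$ would be a principal ideal of $\mathcal O$, by Lemma 7. But its class is $[\mathfrak p]^{-4}\ne1$.

So $\Gamma_2$ has no two-generated profinitely dense subgroup, free or not. Theorem A now gives $\alpha(\Gamma_2)=3$. ∎

## 8. A by-product

Wittenberg [Wi, Question 2.11] asked whether strong approximation survives the removal of a closed subset of codimension two. For simply connected semisimple groups, this was known in the quasi-split case [CLX], and for isotropic $k$-simple groups and spin groups [CH], [CHZ]. Theorem D gives it for all such groups, provided $\Sigma$ contains the archimedean places, as we assume throughout.

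**Corollary 8.** *Suppose that no $k$-simple factor of $\mathbf G$ is compact at every place of $\Sigma$. Let $Z\subset\mathbf G$ be closed of codimension at least $2$, and let $V=\mathbf G\setminus Z$. Then $V(k)$ is dense in the space $V(\mathbb A_k^\Sigma)$ of adelic points away from $\Sigma$.*

*Proof.* It suffices to find a rational point in each nonempty open set
$$\prod_{v\in T}W_v\times\prod_{v\notin T\cup\Sigma}V(\mathcal O_v).$$
Here $T$ is finite and disjoint from $\Sigma$, and $\mathbf G$ has good reduction outside $T\cup\Sigma$. The set $V(\mathcal O_v)$ consists of the points of $\mathbf G(\mathcal O_v)$ whose reduction is not in $Z$.

By strong approximation for $\mathbf G$, choose $g_0\in\mathbf G(k)$ that lies in each $W_v$ and is integral outside $T\cup\Sigma$. Choose a principal congruence subgroup $\Delta\le\mathbf G(\mathcal O_\Sigma)$, of level supported on $T$, with $g_0\Delta\subset W_v$ for all $v\in T$. It is finitely generated and Zariski dense in $\operatorname{Res}_{k/\mathbb Q}\mathbf G$. Let $X_n$ be a random walk on $\Delta$.

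Consider the places $v\notin T\cup\Sigma$ above primes $p\le M$, with residue fields $\mathbb F_v$. The group $\Delta$ maps onto the product of the corresponding groups $\mathbf G(\mathbb F_v)$. So the probability that $g_0X_n$ avoids $Z$ at all these places tends to
$$\prod_v\frac{|V(\mathbb F_v)|}{|\mathbf G(\mathbb F_v)|}.$$
Each factor is positive and equals $1-O(|\mathbb F_v|^{-2})$. So the product is at least some $\kappa>0$ independent of $M$.

Over $\overline{\mathbb Q}$ we have $\operatorname{Res}_{k/\mathbb Q}\mathbf G=\prod_\sigma\mathbf G^\sigma$. The union $Z'$ of the preimages of the subvarieties $(g_0^{-1}Z)^\sigma$ is defined over $\mathbb Q$ and has codimension at least $2$. For large $p$, if $g_0X_n$ reduces into $Z$ at a place above $p$, then $X_n\bmod p\in Z'(\mathbb F_p)$. By Theorem D, this happens for some $p>M$ with probability $O(M^{-1}+e^{-cn})$.

Choose $M$ and then $n$ large, so that this probability is less than $\kappa/2$. Then $g_0X_n$ lies in the given open set with positive probability. ∎
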